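\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\pp}{\mathfrak{p}}
\DeclareMathOperator{\Card}{Card}
\title{Bifix codes and transcendental numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study numbers whose digits, in an arbitrary algebraic base, form a word of
complexity $p(n)$ with $\liminf p(n)/n<\infty$. We prove that such a number is
algebraic if and only if its tails take finitely many values. Using maximal
bifix decoding, we deduce that natural codings of regular interval exchanges,
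and more generally uniformly recurrent dendric words, represent transcendental
numbers in every algebraic base.
\end{abstract}
\tableofcontents

\section{Introduction}
This paper concerns the relation between the combinatorics of an infinite word
and the arithmetic nature of the number that it represents. Let $\beta$ be an
algebraic number with $|\beta|>1$, let $x=x_0x_1\cdots$ be a word on a finite
set of integers, and set
\[
\xi=\sum_{n\ge0}x_n\beta^{-n-1}.
\]
We say that $x$ has \emph{low complexity} if the number $p(n)$ of its factors of
length $n$ satisfies $\liminf p(n)/n<\infty$. For an integer base, Ferenczi and
Mauduit~\cite{FM} proved that $\xi$ is transcendental when $x$ is Sturmian.
Adamczewski and Bugeaud~\cite{AB1} proved that $\xi$ is transcendental or lies
in $\Q(\beta)$ for every word of low complexity, provided $\beta$ is a Pisot or
a Salem number. To our knowledge, it has remained open whether this restriction
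on $\beta$ can be removed.

The difficulty is that a repetition in $x$ gives an approximation of $\xi$
whose quality depends on $|\beta|$, while its height depends on all the absolute
values of $\beta$. For a general base, this method requires repetitions of large
exponent~\cite{AB2}. Other methods have settled the question for particular
families: automatic words~\cite{AF}, Sturmian words~\cite{BL,LOW}, certain
Arnoux--Rauzy and Pisot morphic words~\cite{K1,K2} and, most recently, dendric
words under a hypothesis of pure discrete spectrum~\cite{SS}. Typical interval
exchanges are weakly mixing~\cite{AvF} and belong to none of these families.

Our main result removes the restriction and describes the exceptions. For a word
of low complexity and any algebraic base, $\xi$ is algebraic if and only if the
tails $\sum_{n}x_{k+n}\beta^{-n-1}$ take finitely many values, and it then lies
in $\Q(\beta)$ (Theorem~\ref{thMain}). Each letter may have its own base, and
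the series may be summed at a $p$-adic place.

For interval exchanges, we eliminate the exceptions by an idea of Berth\'e, De
Felice, Dolce, Leroy, Perrin, Reutenauer and Rindone~\cite{BIE}. They observe
that an action of the letters on a finite set corresponds to a maximal bifix
code, and that decoding a regular interval exchange by such a code gives a
regular interval exchange again. A finite set of tails carries such an action,
and their theorem forces it to be a single point. Thus every natural coding of a
regular interval exchange, with digits which are not all equal, represents a
transcendental number in every algebraic base. The same holds for all uniformly
recurrent dendric words (Theorem~\ref{thTree}). The relation between dendric
words and bases of the free group is also used by Seo and Steiner~\cite{SS}.

The arithmetic ingredient is a lower bound for linear combinations whose
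coefficients are sums of units (Theorem~\ref{thInequality}). Its point is that
it does not depend on the number of units. The proof multiplies one small linear
form by many monomials before applying the Subspace Theorem. This device comes
from the work of Steinmetz~\cite{St} and of Ru and Vojta~\cite{RV} on moving
targets, and a related use of it with units appears in~\cite{BCZ}. For earlier
applications of the Subspace Theorem to power series at algebraic points,
see~\cite{CZ}.

Here is the plan.

In Section~\ref{secWords}, we define the value of an infinite word. We show that
a word of low complexity can be cut into long blocks built from a bounded number
of words (Proposition~\ref{propBlocks}).

Section~\ref{secUnits} contains the lower bound just mentioned.

In Section~\ref{secLow}, we prove the main result. We also obtain the
alternative between $\Q(\beta)$ and transcendence for all morphic words of
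exponential growth, whatever their complexity (Theorem~\ref{thMorphic}).

Bifix codes and interval exchanges are treated in Section~\ref{secTree}.

In Section~\ref{secMaps}, we turn to piecewise affine maps. We show that the
$\beta$-expansion of an algebraic number is ultimately periodic or has
superlinear complexity (Corollary~\ref{corBeta}), and that injective piecewise
affine contractions with algebraic parameters are asymptotically periodic
(Theorem~\ref{thContraction}).

\section{Words and their values}\label{secWords}
Let $A$ be a finite alphabet and let $x=x_0x_1\cdots$ be an infinite word on
$A$. We write $x[i,j)=x_i\cdots x_{j-1}$. A factor $w$ of $x$ is
\emph{right-special} if $wa$ is a factor for at least two letters $a$. For the
basic notions on words, including the theorem of Fine and Wilf, see~\cite{Lo}.

\subsection{Affine systems}
Let $K$ be a number field. For each place $\pp$ of $K$, let $\|\cdot\|_\pp$ be
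the usual normalized absolute value, so that the product formula holds. We fix a
place $v$, archimedean or not, and we denote by $K_v$ the completion.

An \emph{affine system} over $K$ is a family of maps
\[
f_a(t)=\alpha_at+b_a\qquad(a\in A)
\]
with $\alpha_a,b_a\in K$ and $0<\|\alpha_a\|_v<1$. For $w=a_1\cdots a_m$, we set
$f_w=f_{a_1}\circ\cdots\circ f_{a_m}$. We denote by $\alpha_w$ the slope of
$f_w$ and, if $w$ is nonempty, by $\varphi_w\in K$ its unique fixed point. There
is a constant $\theta>0$ such that
\begin{equation}
\|\alpha_w\|_v\le e^{-\theta|w|}.\label{eqTheta}
\end{equation}

The \emph{value} of $x$ is
\[
\xi(x)=\sum_{n\ge0}\alpha_{x[0,n)}\,b_{x_n}\in K_v,
\]
and its \emph{tails} are the numbers $\xi_k=\xi(x_kx_{k+1}\cdots)$. They are
bounded in $K_v$ and satisfy
\begin{equation}
\xi_i=f_{x[i,j)}(\xi_j)\qquad(i\le j).\label{eqTails}
\end{equation}
By~\eqref{eqTheta}, no other bounded sequence satisfies~\eqref{eqTails}.

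Note that if $\xi_i=\xi_j$ for some $i<j$, then $\xi_i=\varphi_{x[i,j)}$ and
thus $\xi(x)\in K$. This applies in particular when the set of tails is finite.

\begin{example}\label{exBase}
Let $\beta$ be a complex algebraic number with $|\beta|>1$ and let
$(c_a)_{a\in A}$ be algebraic numbers. For $f_a(t)=(t+c_a)/\beta$, the value of
$x$ is $\sum_n c_{x_n}\beta^{-n-1}$. One has $\varphi_a=c_a/(\beta-1)$.
\end{example}

A word which is not ultimately periodic may have finitely many tails.

\begin{example}\label{exGolden}
Take $\beta=(1+\sqrt5)/2$ and the digits $0,1$. Then $f_{100}=f_{011}$. The image
of a Sturmian word under $a\mapsto100$, $b\mapsto011$ has linear complexity and
is not ultimately periodic. Its tails $\xi_{3k}$ are all equal to
$\varphi_{100}$.
\end{example}

\subsection{Blocks}
The first part of the next proof is the classical reduction of a Rauzy graph, as
in~\cite{Bo}. The second part deals with the short cycles of this graph.

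\begin{proposition}\label{propBlocks}
Let $x$ be a word of low complexity which is not ultimately periodic. There is
an integer $r$ such that, for infinitely many $L$, one can find a set $Z$ of at
most $r$ nonempty words of length at most $rL$ and a factorization
$x=y_1y_2\cdots$ with the following properties.
\begin{enumerate}
\item[\rm(i)] One has $L/2<|y_k|\le rL$ for all $k$.
\item[\rm(ii)] Each $y_k$ is a product of at most $r$ powers of words of $Z$.
\end{enumerate}
\end{proposition}
\begin{proof}
Since $p$ is nondecreasing, there is an integer $c\ge1$ such that $p(2N)\le cN$
for infinitely many $N$. For each such $N$, some $L$ with $N\le L<2N$ satisfies
\[
p(L+1)-p(L)\le c,\qquad p(L)\le cL.
\]
Call a factor of length $L$ \emph{marked} if it is right-special or is a prefix
of $x$. There are at most $c+1$ marked words. Call a position $i$ marked if
$x[i,i+L)$ is marked.

Any $p(L)$ consecutive positions include a marked one. Otherwise the same word
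of length $L$ would occur at two of them, with no right-special word in between,
and $x$ would be ultimately periodic. Call \emph{segment} a word $x[i,j)$ where
$i<j$ are consecutive marked positions. It has length at most $cL$. It is
determined by $x[i,i+L+1)$, because an unmarked word has only one right
extension. The marked words have at most $(c+1)+c$ right extensions in all, so
there are at most $2c+1$ segments.

For a marked word $w$, let $z_w$ be the prefix of $w$ whose length is the least
period of $w$. Suppose that $w$ occurs at positions $i<j\le i+L/2$. Then $j-i$ is
a period of $w$, and it is a multiple of $|z_w|$ by the theorem of Fine and Wilf.
Thus $x[i,j)$ is a power of $z_w$. Let $Z$ consist of the segments and of the
words $z_w$, and set $r=3c+2$.

Given a marked position $i$, let $i^+$ be the first marked position larger than
$i+L/2$. Then $L/2<i^+-i\le L/2+cL$. To go from $i$ to $i^+$, we move to the last
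occurrence of the current marked word at a position at most $i+L/2$, we follow
one segment, and we repeat. No marked word is used twice. Hence $x[i,i^+)$ is a
product of at most $2(c+1)$ powers of words of $Z$. Iterating $i\mapsto i^+$ from
$i=0$ gives the factorization.
\end{proof}

The words $y_k$ are called the \emph{blocks}. If
$y=z_1^{e_1}\cdots z_m^{e_m}$ and $p_i=z_1^{e_1}\cdots z_i^{e_i}$, then
\begin{equation}
f_y(0)=\sum_{i=1}^m(\alpha_{p_{i-1}}-\alpha_{p_i})\,\varphi_{z_i}.\label{eqBlock}
\end{equation}
Indeed, $f_{uw}(0)=f_u(0)+\alpha_uf_w(0)$ and
$f_{z^e}(0)=(1-\alpha_z^e)\varphi_z$.

\section{Sums of units}\label{secUnits}
In this section, we recall the Subspace Theorem and we derive from it the lower
bound on which the paper rests (Theorem~\ref{thInequality}).

\subsection{Heights}
The \emph{height} of $t\in K$ is $h(t)=\sum_\pp\log\max(1,\|t\|_\pp)$. We use the
following standard facts (see~\cite{BG}). One has $h(st)\le h(s)+h(t)$ and
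$h(s+t)\le h(s)+h(t)+O(1)$. For $t\ne0$, one has $h(1/t)=h(t)$ and
$\bigl|\log\|t\|_v\bigr|\le h(t)$. There is a positive integer $q\le e^{h(t)}$
such that $qt$ is an algebraic integer. Finally, $K$ has finitely many elements
of height below a given bound.

For an affine system, there is a constant $\Theta$ such that, for every nonempty
word $w$,
\begin{equation}
h(\alpha_w),\ h(f_w(0)),\ h(\varphi_w)\ \le\ \Theta|w|.\label{eqHeight}
\end{equation}
Indeed, $\|f_w(0)\|_\pp$ is at most
$\prod_a\max(1,\|b_a\|_\pp)\max(1,\|\alpha_a\|_\pp)^{|w|}$, with an additional
factor $|w|^2$ when $\pp$ is archimedean, and $\varphi_w=f_w(0)/(1-\alpha_w)$.

Let $V$ be a finite set of places containing $v$ and the archimedean places. An
element $t\in K$ is a \emph{$V$-integer} if $\|t\|_\pp\le1$ for all
$\pp\notin V$, and a \emph{$V$-unit} if $\|t\|_\pp=1$ for all $\pp\notin V$. We
need the Subspace Theorem in the following form
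(see~\cite[Corollary 7.2.5]{BG}).

\begin{theorem}[Schmidt, Schlickewei]\label{thSubspace}
Let $m\ge2$ and $\varepsilon>0$. For each $\pp\in V$, let
$\ell_{\pp,1},\ldots,\ell_{\pp,m}$ be linearly independent linear forms on $K^m$.
The nonzero vectors $y=(y_1,\ldots,y_m)$ of $V$-integers such that
\[
\prod_{\pp\in V}\prod_{i=1}^m\|\ell_{\pp,i}(y)\|_\pp<
\Bigl(\prod_\pp\max_i\|y_i\|_\pp\Bigr)^{-\varepsilon}
\]
lie in finitely many hyperplanes of $K^m$.
\end{theorem}

\subsection{Sequences of linear height}\label{secSequences}
We fix a group $\Gamma$ of $V$-units and a sequence of positive integers $L_n$
tending to infinity. To avoid repeated extractions of subsequences, we also fix
a nonprincipal ultrafilter on the integers. Limits are taken along it, and a
property holds for \emph{almost all} $n$ if it holds on a set of the
ultrafilter. Thus a property or its negation holds for almost all $n$, and a
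sequence with finitely many values is constant for almost all $n$.

Let $\HH$ be the set of sequences $t=(t_n)$ in $K$ such that, for some constant
$C$, one has $h(t_n)\le CL_n$ for almost all $n$. Two sequences are identified if
they agree for almost all $n$. Then $\HH$ is a field, which contains $K$ as the
constant sequences. An element of $\HH$ is \emph{integral} if it is represented
by $V$-integers. It is a \emph{unit} if it is represented by elements of
$\Gamma$.

For $t\ne0$ in $\HH$, we define the real numbers
\[
\bar h(t)=\lim\frac{h(t_n)}{L_n},\qquad
\nu(t)=-\lim\frac{\log\|t_n\|_v}{L_n},\qquad
N(t)=\lim\frac{1}{L_n}\sum_{\pp\in V}\log\|t_n\|_\pp,
\]
and we set $\nu(0)=+\infty$. The map $\nu$ vanishes on the nonzero constants and
it is a valuation, even if $v$ is archimedean:
\[
\nu(st)=\nu(s)+\nu(t),\qquad\nu(s+t)\ge\min(\nu(s),\nu(t)).
\]
One has $\nu(t)\le\bar h(t)$ and $N(t)\le\bar h(t)$. By the product formula,
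$N(t)\ge0$ if $t$ is integral, and $N(ut)=N(t)$ if $u$ is a unit.

\begin{proposition}\label{propBases}
Let $y_1,\ldots,y_m\in\HH$ be integral and linearly independent over $K$. For any
basis $y'_1,\ldots,y'_m$ of the $K$-vector space that they span, one has
\[
\sum_i\nu(y'_i)\le\sum_i\nu(y_i)+\sum_iN(y_i).
\]
\end{proposition}
\begin{proof}
This is clear for $m=1$. For $m\ge2$, let $\ell_{v,i}$ be the form such that
$y'_i=\ell_{v,i}(y_1,\ldots,y_m)$, and take the coordinate forms at the other
places of $V$. Let $\Pi_n$ be the double product of Theorem~\ref{thSubspace} at
the vector $(y_{1,n},\ldots,y_{m,n})$. Then
\[
\lim\frac{\log\Pi_n}{L_n}=\sum_iN(y_i)+\sum_i\nu(y_i)-\sum_i\nu(y'_i).
\]
Suppose that this is negative. For some constant $C$, one has
$\prod_\pp\max_i\|y_{i,n}\|_\pp\le e^{CL_n}$ for almost all $n$. Hence, for a
small enough $\varepsilon>0$, the inequality of Theorem~\ref{thSubspace} holds
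for almost all $n$. One hyperplane then contains the vector for almost all $n$,
which contradicts the independence of the $y_i$.
\end{proof}

Let $R$ be the $K$-vector space spanned by the units. It is a subring of $\HH$.
For a real number $\gamma$, let $R_\gamma$ be the subspace spanned by the units
of valuation $\gamma$. The next statement is a form of the known lower bound for
sums of units (see~\cite{Ev}). We include the short proof.

\begin{proposition}\label{propGraded}
The ring $R$ is the direct sum of the spaces $R_\gamma$. The valuation of a
nonzero $G\in R$ is the least $\gamma$ such that the component $G_\gamma$ of $G$
in $R_\gamma$ is nonzero.
\end{proposition}
\begin{proof}
Let $u_1,\ldots,u_m$ be units linearly independent over $K$ and let
$c_1,\ldots,c_m\in K$ be nonzero. Then
\begin{equation}
\nu(c_1u_1+\cdots+c_mu_m)=\min_i\nu(u_i).\label{eqMin}
\end{equation}
One inequality holds for any valuation. The other is
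Proposition~\ref{propBases}, applied to the basis in which the sum replaces a
$u_i$ of least valuation.

In a minimal dependent family of units, each member is a combination with
nonzero coefficients of the others, which are independent.
Applying~\eqref{eqMin} to a member of largest valuation, we see that all members
have the same valuation. Consequently, if we choose for each $\gamma$ an
independent family of units of valuation $\gamma$, the union of these families
is independent. Both assertions now follow from~\eqref{eqMin}.
\end{proof}

\subsection{A lower bound}
In the following result, the constant $\kappa$ depends neither on the number of
units in the coefficients $G_j$ nor on their heights.

\begin{theorem}\label{thInequality}
Let $Q_1,\ldots,Q_s\in\HH$ be linearly independent over $R$. There is a real
number $\kappa$ such that, for all $G_1,\ldots,G_s\in R$,
\[
\nu(G_1Q_1+\cdots+G_sQ_s)\le\min_j\nu(G_j)+\kappa.
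\]
If the $Q_j$ are integral, one may take $\kappa=3\sum_j\bar h(Q_j)$.
\end{theorem}
\begin{proof}
There is a nonzero $q\in\HH$ such that all $qQ_j$ are integral, and multiplying
by $q$ changes the left side by the constant $\nu(q)$. We may thus assume that
the $Q_j$ are integral. We may also assume that the $G_j$ are not all zero. Set
\[
\gamma=\min_j\nu(G_j),\qquad\Phi=\sum_jG_jQ_j,\qquad
\Phi_0=\sum_j(G_j)_\gamma Q_j.
\]
By Proposition~\ref{propGraded} and the independence of the $Q_j$, we have
$\Phi_0\ne0$.

Write the $G_j$ as $K$-linear combinations of units $u_1,\ldots,u_T$. Let $W_m$
be the $K$-vector space spanned by the products of at most $m$ of these units,
with repetitions allowed. Since $1\le\dim W_m\le(m+1)^T$, there is an $m$ such
that
\[
\dim W_{m+1}\le2\dim W_m.
\]
Choose bases $e_1,\ldots,e_d$ of $W_m$ and $g_1,\ldots,g_{d'}$ of $W_{m+1}$ made
of units.

The elements $g_iQ_j$ are integral and linearly independent over $K$. Let $Y$ be
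the space that they span. We grade $Y$ by giving to $g_iQ_j$ the degree
$\nu(g_i)$. By Proposition~\ref{propGraded}, $uQ_j$ is homogeneous of degree
$\nu(u)$ for every unit $u\in W_{m+1}$. Thus $e_k\Phi$ belongs to $Y$, and its
component of least degree is $e_k\Phi_0$, of degree $\nu(e_k)+\gamma$.

The $d$ elements $e_k\Phi_0$ are homogeneous, and they are linearly independent
because $\HH$ is a field. We apply the exchange lemma in each degree. It gives
distinct elements $y_1,\ldots,y_d$ of the basis $(g_iQ_j)$, with $y_k$ of degree
$\nu(e_k)+\gamma$, such that replacing each $y_k$ by $e_k\Phi_0$ yields a basis
of $Y$. Adding terms of higher degree to the elements of a homogeneous basis
gives a basis again. Hence replacing each $y_k$ by $e_k\Phi$ also yields a basis
of $Y$.

By Proposition~\ref{propBases},
\[
\sum_{k=1}^d\nu(e_k\Phi)\le\sum_{k=1}^d\nu(y_k)+d'\sum_jN(Q_j).
\]
Now $\nu(y_k)\le\nu(e_k)+\gamma+\max_j\bar h(Q_j)$ and $d'\le2d$. Cancelling the
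terms $\nu(e_k)$ and dividing by $d$, we obtain
$\nu(\Phi)\le\gamma+3\sum_j\bar h(Q_j)$.
\end{proof}

\section{Words of low complexity}\label{secLow}
When Section~\ref{secUnits} is applied to an affine system, we take for $\Gamma$
the group generated by the slopes. We choose $V$ so large that the $\alpha_a$
are $V$-units and the $b_a$ are $V$-integers.

\subsection{Algebraic values}
We can now prove the main result. The idea is to compute each tail from $\xi(x)$
and from the blocks which precede it. The contribution of a distant block is
very large, whereas the tail is bounded. By Theorem~\ref{thInequality}, the large
contributions must cancel exactly, so that only the last few blocks matter.

\begin{theorem}\label{thMain}
Let $x$ be a word of low complexity. For any affine system over a number field
$K$, the value $\xi(x)$ is algebraic if and only if the set of tails of $x$ is
finite. In particular, $\xi(x)$ is transcendental or belongs to $K$.
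\end{theorem}
\begin{proof}
We have seen that $\xi=\xi(x)$ is in $K$ if the set of tails is finite.
Conversely, assume that $\xi$ is algebraic. Replacing $K$ by the subfield
$K(\xi)$ of $K_v$, we may assume that $\xi\in K$. We may also assume that $x$ is
not ultimately periodic.

Let $L_1<L_2<\cdots$ be lengths given by Proposition~\ref{propBlocks}. List the
corresponding sets as $Z_n=\{z_{n,1},\ldots,z_{n,r}\}$, with repetitions if
necessary. By~\eqref{eqHeight}, the sequences $P_i=(\varphi_{z_{n,i}})_n$ belong
to $\HH$. Among $1,\xi,P_1,\ldots,P_r$, choose a maximal family
$Q_1,\ldots,Q_s$ linearly independent over $R$. Since $R$ is a domain, there is a
nonzero $D\in R$ such that
\begin{equation}
D\xi,\ DP_1,\ \ldots,\ DP_r\ \in\ RQ_1+\cdots+RQ_s.\label{eqD}
\end{equation}
Let $\kappa$ be given by Theorem~\ref{thInequality} and set
$\gamma_0=\nu(D)-\kappa$.

We fix sequences representing $D$ and the $Q_j$. For a given $n$, a \emph{term}
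is an expression $c\,u\,Q_{j,n}$ with $c\in K$ and $u\in\Gamma$. We call $u$ its
\emph{multiplier}. By~\eqref{eqD}, \eqref{eqBlock} and~\eqref{eqHeight}, there
are a finite set $E\subset K$ and a constant $C$ such that the following holds
for almost all $n$. One has $D_n\ne0$, and each of the numbers
\[
D_n\xi,\qquad-D_nf_y(0)/\alpha_y\quad\text{($y$ a block for $L_n$)}
\]
is a sum of at most $C$ terms with $c\in E$ and $h(u)\le CL_n$. From now on we
consider only such $n$, and we fix these sums.

Let $x=y_1y_2\cdots$ be the factorization for $L_n$ and let $t_k$ be the tail
which follows $y_1\cdots y_k$. Then $t_0=\xi$ and, by~\eqref{eqTails},
\begin{equation}
D_nt_k=D_nt_{k-1}/\alpha_{y_k}-D_nf_{y_k}(0)/\alpha_{y_k}.\label{eqStep}
\end{equation}
We define lists of terms $\LL_k$. The list $\LL_0$ consists of the terms of
$D_n\xi$. To obtain $\LL_k$, we divide all multipliers of $\LL_{k-1}$ by
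$\alpha_{y_k}$ and we append the terms of $-D_nf_{y_k}(0)/\alpha_{y_k}$. The
\emph{age} of a term is the number of these divisions that it has undergone. A
list has at most $C$ terms of each age. By~\eqref{eqTheta} and~\eqref{eqHeight},
the multiplier $u$ of a term of age $i$ satisfies
\begin{equation}
h(u)\le(C+ir\Theta)L_n,\qquad\log\|u\|_v\ge(i\theta/2-C)L_n.\label{eqAge}
\end{equation}
Choose an integer $J\ge0$ such that $C-(J+1)\theta/2<\gamma_0$. Say that $k$ is
\emph{good} if $D_nt_k$ is the sum of a sublist of $\LL_k$ made of terms of age
at most $J$. Note that $0$ is good.

We claim that, for almost all $n$, every $k$ is good. Otherwise, for almost all
$n$, there is a least $k=k_n\ge1$ which is not good. Since $k-1$ is good,
\eqref{eqStep} shows that $D_nt_k$ is the sum of a sublist of $\LL_k$ made of
terms of age at most $J+1$. This sublist has bounded length. Thus its length,
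and the coefficient $c$, the index $j$ and the age of each of its terms, are
constant for almost all $n$. By~\eqref{eqAge}, its multipliers define units of
$\HH$. Hence the sequence $t$ formed by the tails $t_{k_n}$ is in $\HH$ and,
grouping the terms according to $j$, we have
\[
Dt=G_1Q_1+\cdots+G_sQ_s
\]
with $G_j\in R$.

The tails are bounded in $K_v$, so that $\nu(t)\ge0$.
Theorem~\ref{thInequality} then gives $\nu(G_j)\ge\gamma_0$ for all $j$. By
Proposition~\ref{propGraded}, the terms whose multiplier has valuation less than
$\gamma_0$ add up to zero, and we may delete them. By~\eqref{eqAge} and the
choice of $J$, they include all terms of age $J+1$. Thus $k_n$ is good for almost
all $n$. This contradiction proves the claim.

Fix one $n$ for which every $k$ is good. Each $D_nt_k$ is a sum of at most
$C(J+1)$ terms of bounded height, so the $t_k$ take finitely many values. Every
tail of $x$ is of the form $f_w(t_k)$ with $|w|\le rL_n$. Therefore the set of
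tails is finite.
\end{proof}

For the system of Example~\ref{exBase}, this is the extension of the theorem of
Adamczewski and Bugeaud to all algebraic bases. Example~\ref{exGolden} shows
that a finite set of tails cannot be replaced by ultimate periodicity in the
statement.

\subsection{Morphic words}
Fixed points of primitive morphisms have low complexity, but other morphic words
may have quadratic complexity. The last assertion of Theorem~\ref{thMain} still
holds for them when the growth is exponential. For an integer base, this is due
to Adamczewski, Cassaigne and Le Gonidec~\cite{ACL}.

\begin{theorem}\label{thMorphic}
Let $\sigma:A^*\to A^*$ be a morphism and let $a$ be a letter such that
$\sigma(a)$ begins with $a$. Assume that $|\sigma^n(a)|\ge\lambda^n$ for some
$\lambda>1$ and all large $n$. For any affine system over a number field $k$,
the value of $x=\sigma^\omega(a)$ is transcendental or belongs to $k$.
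\end{theorem}
\begin{proof}
Suppose that $\xi=\xi(x)$ is algebraic and not in $k$, and set $K=k(\xi)$. We may
assume that every letter occurs in $x$. There is then a constant $C$ such that
$|\sigma^n(b)|\le C|\sigma^n(a)|$ for all $b\in A$ and all $n$.

Let $M>1$ and choose $m$ with $\lambda^m>M$. The growth hypothesis implies that
$|\sigma^{n+m}(a)|\ge M|\sigma^n(a)|$ for infinitely many $n$. We apply
Section~\ref{secSequences} with $L_n=|\sigma^n(a)|$ and an ultrafilter containing
this set of $n$. Consider the integral elements
\[
P_b=\bigl(f_{\sigma^n(b)}(0)\bigr)_n\quad(b\in A),\qquad
P=\bigl(f_{\sigma^{n+m}(a)}(0)\bigr)_n.
\]
The nonzero $P_b$ satisfy $\bar h(P_b)\le C\Theta$. By~\eqref{eqTheta}
and~\eqref{eqTails}, we have $\nu(\xi-P)\ge\theta M$.

Let $R'\subset R$ be the $k$-vector space spanned by the units. Since
$\sigma^{n+m}(a)$ is the image under $\sigma^n$ of the fixed word $\sigma^m(a)$,
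we have $P\in\sum_bR'P_b$. Among $1$ and the $P_b$, choose a maximal family
$Q_1=1,Q_2,\ldots,Q_s$ linearly independent over $R'$. It is also independent
over $R$, as one sees by expanding a relation on a basis of $K$ over $k$. Write
$DP=\sum_jG_jQ_j$ with $D,G_j\in R'$ and $D\ne0$. Then
\[
D(\xi-P)=(\xi D-G_1)Q_1-G_2Q_2-\cdots-G_sQ_s.
\]
Set $\gamma=\nu(D)$. The components $D_\gamma\ne0$ and $(G_1)_\gamma$ are
represented by sequences in $k$. Since $\xi\notin k$, we have
$\xi D_\gamma\ne(G_1)_\gamma$ and thus $\nu(\xi D-G_1)\le\nu(D)$.
Theorem~\ref{thInequality} now gives
\[
\theta M\le\nu(\xi-P)\le3C\Theta\Card(A).
\]
The right side does not depend on $M$, a contradiction.
\end{proof}

Distinct letters may have the same affine map, so the theorem covers the images
of $x$ under letter-to-letter morphisms. The proof gives nothing for morphisms
of polynomial growth.

\section{Interval exchanges and tree sets}\label{secTree}
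We show in this section that the phenomenon of Example~\ref{exGolden} does not
occur for regular interval exchanges. Our terminology is that of~\cite{BIE}.

\subsection{Maximal bifix decoding}
Let $S$ be the set of factors of an infinite word in which every letter of $A$
occurs. It is \emph{uniformly recurrent} if each of its words occurs in all its
sufficiently long words. The \emph{extension graph} of $w\in S$ is the bipartite
graph which joins a left copy of $a$ to a right copy of $b$ whenever $awb\in S$.
A uniformly recurrent set is a \emph{tree set} if all these graphs are trees.
The infinite word is then called \emph{dendric}, and its complexity is
$(\Card(A)-1)n+1$ (see~\cite{ACT}).

An interval exchange transformation is \emph{regular} if its nonzero separation
points have infinite and pairwise disjoint orbits. Its \emph{natural codings}
record the successive intervals visited by a point. They all have the same set
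of factors, which is a uniformly recurrent tree set~\cite{BIE,FZ}. Sturmian and
Arnoux--Rauzy words are also dendric.

A set $X$ of nonempty words is a \emph{bifix code} if none of its words is a
proper prefix or a proper suffix of another. A bifix code $X\subset S$ is
\emph{$S$-maximal} if it is maximal among the bifix codes contained in $S$. Let
$g:B^*\to A^*$ be a morphism mapping an alphabet $B$ bijectively onto $X$. The set
$g^{-1}(S)$ is the \emph{decoding} of $S$ by $X$.

The first assertion below is the main result of~\cite{BIE} for interval
exchanges, and is proved in~\cite{MBD} for tree sets. The second one is part of
the Finite Index Basis Theorem~\cite[Theorem 4.4]{FIB}.

\begin{theorem}[Berth\'e et al.]\label{thDecoding}
Let $S$ be a uniformly recurrent tree set containing $A$ and let $X$ be a finite
$S$-maximal bifix code.
\begin{enumerate}
\item[\rm(i)] The decoding of $S$ by $X$ is a uniformly recurrent tree set. It
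comes from a regular interval exchange if $S$ does.
\item[\rm(ii)] The set $X$ is a basis of a subgroup of finite index of the free
group $F_A$.
\end{enumerate}
\end{theorem}

\subsection{Transcendence}
The following statement involves no arithmetic. For an interval exchange, its
proof amounts to placing one copy of the interval over each tail, which gives an
exchange on a stack as in~\cite[Section 4.4]{BIE}.

\begin{proposition}\label{propStack}
Let $x$ be a uniformly recurrent dendric word on $A$. If the set of tails of $x$
for an affine system is finite, then all the maps $f_a$ have the same fixed
point.
\end{proposition}
\begin{proof}
Let $S$ be the set of factors of $x$ and let $\Omega$ be the set of tails. For
$a\in A$, the map $f_a^{-1}$ induces a partial injection from $\Omega$ to itself.
We extend it to a permutation of $\Omega$. This defines a right action of $A^*$
on $\Omega$ and, by~\eqref{eqTails}, we have $\xi_0\cdot x[0,k)=\xi_k$ for all
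$k$.

Let $X$ be the set of nonempty words of $S$ which fix $\xi_0$ and have no
nonempty proper prefix fixing $\xi_0$. Since the letters act by permutations, $X$
is a bifix code.

Every sufficiently long word of $S$ has a prefix in $X$. Otherwise, by
compactness, there would be an infinite word $x'$ with all its factors in $S$ and
no nonempty prefix fixing $\xi_0$. Each prefix of $x'$ occurs again in $x'$, so
$x'$ has prefixes $u_1,u_2,\ldots$ such that each is a proper suffix of the next.
Two of them, say $u_i$ and $u_j=wu_i$, induce the same permutation. The nonempty
prefix $w$ then acts as the identity, a contradiction. It follows that $X$ is
finite. It also follows that every word of $S$ is comparable for the prefix order
with a word of $X$, so that $X$ is $S$-maximal.

We can thus write $x=w_1w_2\cdots$ with $w_i\in X$. The tail which follows
$w_1\cdots w_i$ is $\xi_0$, whence $f_{w_i}(\xi_0)=\xi_0$ for all $i$. By
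Theorem~\ref{thDecoding}(i), the decoding of $S$ by $X$ is uniformly recurrent.
Hence every word of $X$ is one of the $w_i$, and $f_w(\xi_0)=\xi_0$ for all
$w\in X$.

The map $a\mapsto f_a$ extends to a morphism from $F_A$ into the affine group of
$K_v$. By Theorem~\ref{thDecoding}(ii), the stabilizer of $\xi_0$ has finite index
in $F_A$. It therefore contains a positive power $a^m$ of each letter $a$. Since
$\varphi_a$ is the only fixed point of $f_a^m$, we obtain $\varphi_a=\xi_0$.
\end{proof}

\begin{theorem}\label{thTree}
Let $x$ be a natural coding of a regular interval exchange transformation or,
more generally, a uniformly recurrent dendric word. For any affine system over a
number field, the value of $x$ is transcendental, unless all the maps $f_a$ have
the same fixed point.
\end{theorem}
\begin{proof}
The word $x$ has linear complexity. If its value is algebraic, its set of tails
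is finite by Theorem~\ref{thMain}, and Proposition~\ref{propStack} applies.
\end{proof}

No assumption is made on the invariant measures or on the spectrum. Note also
that the exception is a real one, since a common fixed point is the value of
every word.

\begin{corollary}\label{corIndependence}
Let $x$ be as in Theorem~\ref{thTree}, let $a_0\in A$ and let $\beta$ be an
algebraic number with $|\beta|>1$. The number $1$ and the numbers
\[
\sum_{n\,:\,x_n=a}\beta^{-n-1}\qquad(a\ne a_0)
\]
are linearly independent over the field of algebraic numbers.
\end{corollary}
\begin{proof}
Let $(c_a)_{a\ne a_0}$ be algebraic numbers, not all zero, and set $c_{a_0}=0$.
The fixed points $c_a/(\beta-1)$ of Example~\ref{exBase} are not all equal. Thus
$\sum_nc_{x_n}\beta^{-n-1}$ is transcendental.
\end{proof}

Since the hypothesis of Theorem~\ref{thTree} is preserved by maximal bifix
decoding, the digits may also be attached to the words of a code.

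\begin{example}
Let $x$ be as in Theorem~\ref{thTree} and let $m\ge1$. The factors of length $m$
form a maximal bifix code, so the word $x[0,m)\,x[m,2m)\cdots$ is uniformly
recurrent and dendric on this new alphabet. Let $(c_a)_{a\in A}$ be algebraic
numbers which are not all equal, and give to each factor the digit of its first
letter. We find that $\sum_nc_{x_{mn}}\beta^{-n-1}$ is transcendental for every
algebraic $\beta$ with $|\beta|>1$.
\end{example}

\section{Piecewise affine maps}\label{secMaps}
When a word is produced by iterating a piecewise affine map, its tails are the
points of an orbit. Theorem~\ref{thMain} then says that an algebraic orbit of low
complexity is finite.

\subsection{Expansions}
Let $\beta>1$ be real and let $T(t)=\beta t\bmod1$. The \emph{$\beta$-expansion}
of $t\in[0,1[$ is the word defined by $x_n=\lfloor\beta T^n(t)\rfloor$.

\begin{corollary}\label{corBeta}
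Let $\beta>1$ and $t\in[0,1[$ be algebraic. Either the $\beta$-expansion of $t$
is ultimately periodic, or its complexity satisfies $p(n)/n\to\infty$.
\end{corollary}
\begin{proof}
For the maps $f_a(s)=(s+a)/\beta$, the tails of the expansion are the points
$T^n(t)$. If the complexity is low, they form a finite set by
Theorem~\ref{thMain}, and the expansion is ultimately periodic.
\end{proof}

The next example uses a $p$-adic place and two different slopes.

\begin{example}
Let $T$ be the map of the $3x+1$ problem on the ring $\Z_2$ of $2$-adic integers:
$T(t)=t/2$ if $t$ is even and $T(t)=(3t+1)/2$ otherwise. Its inverse branches
$f_0(s)=2s$ and $f_1(s)=(2s-1)/3$ form an affine system for the $2$-adic place of
$\Q$. The tails of the parity word $x_n=T^n(t)\bmod2$ are the points $T^n(t)$.
Hence, if $t$ is algebraic and has an infinite orbit, its parity word satisfies
$p(n)/n\to\infty$.
\end{example}

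\subsection{Contractions}
Let $(I_a)_{a\in A}$ be a partition of $[0,1[$ into left-closed, right-open
intervals, whose left endpoints are called the \emph{separation points}. A
\emph{piecewise affine contraction} is a map $T$ from $[0,1[$ to itself which
coincides on each $I_a$ with a map $f_a(t)=\alpha_at+b_a$, where
$0<|\alpha_a|<1$. Natural codings are defined as for interval exchanges.

An injective piecewise affine contraction may have aperiodic codings, although
this does not happen for typical parameters~\cite{NPR}. Laurent and
Nogueira~\cite{LN1,LN2} showed that it does not happen for contracted rotations,
and for more general maps on two intervals, when the parameters are algebraic.
We can treat any number of intervals.

\begin{theorem}\label{thContraction}
Let $T$ be an injective piecewise affine contraction whose separation points and
coefficients $\alpha_a,b_a$ are algebraic. Then $T$ has finitely many natural
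codings, and they are ultimately periodic. In particular, one finite set
contains the accumulation points of all orbits.
\end{theorem}
\begin{proof}
For a word $w$, let $I_w$ be the set of points whose coding begins with $w$, and
set $J_w=T^{|w|}(I_w)$. These sets are intervals, possibly empty or reduced to a
point. Since $T$ is injective, the $J_w$ with $|w|=n$ are pairwise disjoint. If
$J_w$ meets $k$ of the intervals $I_a$, it contains at least $k-1$ nonzero
separation points. By induction, at most $(\Card(A)-1)n+1$ words $w$ of length $n$
satisfy $I_w\ne\emptyset$.

Let $t_0$ be a separation point and set $t_{k+1}=T^{-1}(t_k)$ as long as this is
defined. We claim that the $t_k$ form a finite set. We may assume that they are
defined for all $k$. Let $x_k$ be the letter such that $t_{k+1}\in I_{x_k}$. Then
$t_k=f_{x_k}(t_{k+1})$ and the $t_k$ are bounded, so they are the tails of
$x=x_0x_1\cdots$. The reversal of $x[i,j)$ is a prefix of the coding of $t_j$.
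Hence $x$ has linear complexity. Since $t_0$ is algebraic, the claim follows
from Theorem~\ref{thMain}.

The set $E$ of points whose forward orbit meets a separation point is therefore
finite. On each component of $[0,1[\,\setminus E$ the coding is constant, since by
induction every iterate of $T$ maps this component onto an interval containing no
separation point. Thus there are finitely many codings. They form a set closed
under the shift, so each of them is of the form $uw^\omega$. An orbit with this
coding can accumulate only at the points $\varphi_z$, where $z$ is the reversal
of a cyclic permutation of $w$.
\end{proof}

\end{document}
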